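\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem*{thm}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem*{lem}{Lemma}
\newtheorem*{prop}{Proposition}
\theoremstyle{definition}
\newtheorem*{rem}{Remark}
\newtheorem*{obs}{Observation}
\numberwithin{equation}{subsection}

\newcommand{\Fq}{\mathbb{F}_q}
\newcommand{\Zip}{G\text{-}\mathrm{Zip}^{\mu}}
\newcommand{\Cz}{C_{\mathrm{zip}}}
\newcommand{\Cs}{C^{\sharp}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}

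\begin{document}

\title{On the cone of weights of mod $p$ automorphic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group over $\Fq$, $q\geq 3$, and let $\mu$ be a
minuscule cocharacter. The cone conjecture of Goldring and Koskivirta concerns
schemes which, like Shimura varieties modulo $p$, map smoothly onto the stack of
$G$-zips. It predicts that the weights of automorphic forms on such a scheme span
the same cone as on the stack. In this paper we determine the largest cone that
occurs, in terms of tensor products for a Levi subgroup. As a consequence, the
conjecture holds in every rank when $\mu$ is defined over $\Fq$, and for all
$\mu$ in types $B$ and $C$. This covers all Shimura varieties of Hodge type at
odd primes of good reduction which have degree one in the reflex field. We also
show that the conjecture in its general form fails in type $A_2\times A_2$. The
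proofs combine a Frobenius twist of the good filtration of $k[G]$ with Taylor
expansions along the smallest stratum.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{}
Let $G$ be a connected reductive group over $\Fq$, let $k$ be an algebraic
closure of $\Fq$, and let $\mu$ be a minuscule cocharacter of $G$ with
centralizer $L$. Pink, Wedhorn and Ziegler \cite{PWZ} attach to these data an
algebraic stack $\Zip$ with finitely many points. The special fiber of a Shimura
variety of Hodge type at a good prime maps smoothly to such a stack \cite{Z}, and
the automorphic vector bundles are pulled back along this map. One can therefore
speak of automorphic forms of weight $\la$ on any scheme $X$ over $\Zip$. Let
$C_X$ be the set of those $\la$ for which $X$ carries a non-zero form of weight
$N\la$ for some $N>0$. Let $\Cz$ be the corresponding set for the stack. Hasse
invariants already show that these cones can be larger than their analogues in
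characteristic zero, and that they depend on $q$.

We are concerned with the following two problems.
\vskip .15cm\noindent
(1.1.1) The Cone Conjecture: Decide whether $C_X=\Cz$ for every \emph{zip scheme}
$X$. Here a zip scheme is one whose connected components map smoothly onto
$\Zip$, and whose closed flag strata of length one have only locally constant
functions (cf.\ Section 2.3). Toroidal compactifications of Shimura varieties are
the main examples. The equality was conjectured by Goldring and Koskivirta
\cite[Conjecture 2.1.6]{GK1} for data of connected Hodge type.
\vskip .15cm\noindent
(1.1.2) Describing the Cones: Give a criterion, valid in all ranks, for a weight
to lie in $\Cz$ or in $C_X$.
\vskip .15cm
For Hilbert modular varieties, (1.1.1) was solved by Diamond and Kassaei
\cite{DK} and by Goldring and Koskivirta \cite{GK1}. The latter paper treats all
zip schemes of types $A_1^n$, $C_2$ and split $A_2$. Later these authors
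\cite{GK2} handled $GSp_6$ (for $p\geq 5$) and most unitary groups $GU(r,s)$ with
$r+s\leq 4$, by an explicit descent through the flag strata. Koskivirta
\cite{K3} has treated the Siegel modular varieties of arbitrary genus, and we
claim no novelty for (1.1.1) in the case of those particular schemes. To our
knowledge the conjecture for general zip schemes was known only when the simple
factors have rank at most three. Concerning (1.1.2), the forms on the stack were
described by Koskivirta \cite{K1} and by Imai and Koskivirta \cite{IK} in terms
of invariants of a finite group scheme in induced modules. The cone $\Cz$ has
been computed from this description in special cases, such as $Sp_6$.

\subsection{}
Our starting point is an idea of Bendel, Nakano and Pillen
\cite[Proposition 2.4]{BNP}. In their work on $H^{\bullet}(G(\Fq),k)$ they use
the Lang map to identify $\ind_{G(\Fq)}^Gk$ with $k[G]$ under Frobenius twisted
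conjugation. The Donkin--Koppinen filtration then replaces this module by the
tensor products $H^0(\nu)\otimes H^0(\nu^*)^{(r)}$. The stack $\Zip$ is a
quotient of $G$ by a parabolic version of twisted conjugation, and for central
$\mu$ it is the classifying stack of $G(\Fq)$. The same filtration turns the
existence of forms on the stack into a question about tensor products
(cf.\ Theorem 2.5).

A zip scheme $X$ carries no such filtration. Instead we expand a form on $X$ along
the smallest stratum. The term of lowest height turns out to be a highest weight
vector in a tensor product of the same kind (cf.\ Theorem 3.6). The whole argument
runs as follows.
\[
\begin{array}{ccc}
\text{form on }X & \xrightarrow{\ \text{leading term}\ } &
\text{vector in }H^0(\nu)\otimes H^0_L(N\la)\\[4pt]
&&\Big\downarrow{\scriptstyle\ \text{good filtration}}\\[8pt]
\text{form on }\Zip & \xleftarrow{\ \ \ \ \text{norm}\ \ \ \ } &
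\text{form on an affine bundle over }\Zip
\end{array}
\]

To state the results, let $P\supset L$ be the parabolic subgroup defined by $\mu$
and $U_P$ its unipotent radical. Let $F'$ be the twist of the Frobenius map
defined in Section 2.2. For $K=1$ or $K=U_P$, let $C(K)$ be the set of weights
$\la$ such that
\begin{equation}\label{crit}
\Hom_L\big(V_L(\nu\circ F'),\,H^0(\nu)^K\otimes H^0_L(N\la)\big)\neq 0
\end{equation}
for some $N>0$ and some dominant weight $\nu$ of $G$. We prove the following for
$q\geq 3$.
\begin{itemize}
\item[(i)] Every zip scheme satisfies $C(U_P)=\Cz\subseteq C_X\subseteq C(1)$,
and there is a zip scheme with $C_X=C(1)$ (Theorems 2.5, 3.6, 4.2).
\item[(ii)] Suppose that on each simple factor of $G^{\mathrm{ad}}_k$ the
non-trivial projections of the Galois conjugates of $\mu$ are conjugate. Then
$C_X=\Cz$ for every zip scheme (Theorem 5.2).
\item[(iii)] For $G=\operatorname{Res}_{\mathbb F_{q^2}/\Fq}GL_3$ with signatures
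$(2,1)$ and $(1,2)$, there is a zip scheme with $C_X\neq\Cz$ (Theorem 6.2).
\end{itemize}
Statement (ii) applies to all Shimura varieties of Hodge type with
$\mathbf E_v=\mathbb Q_p$, and to those of types $B$, $C$ and $D^{\mathbb R}$ at
all odd primes of good reduction (Corollary 5.3). In these cases (\ref{crit})
also answers (1.1.2). For instance, the cone of weights of Siegel modular forms
modulo $p$ consists of the integral spectra of the matrices $pA'-A$, where $A$
and $A'$ are positive semidefinite Hermitian matrices with the same eigenvalues
(Corollary 5.4). The scheme in (iii) is not a Shimura variety. For Shimura
varieties not covered by (ii) we obtain only the bounds in (i).

Section 2 introduces the cones and describes two of them by means of good
filtrations. The upper bound for $C_X$ is proved in Section 3, and Section 4 shows
that it is sharp. Section 5 contains the cases in which the conjecture holds, and
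Section 6 contains the counterexample.

\section{Relating $G$-Zips and Tensor Products}

\subsection{Notation}
Our conventions for representations are those of \cite{Jan}. We regard $G$ as a
group over $k$ with Frobenius map $F$. Fix an $F$-stable Borel subgroup $B$ and
an $F$-stable maximal torus $T\subset B$. Let $\Phi\supset\Phi^+\supset\Delta$ be
the roots, positive roots and simple roots, where $B$ corresponds to the
\emph{negative} roots. Let $U$ and $U^+$ be the unipotent radicals of $B$ and of
its opposite. Write $X(T)_+\subset X(T)$ for the dominant weights, $\leq$ for the
dominance order, $w_0$ for the longest element of the Weyl group, and
$\nu^*=-w_0\nu$. Set $\hgt(\chi)=\langle\chi,\rho^\vee\rangle$, where $\rho^\vee$
is half the sum of the positive coroots. Define $\si$ by
$\chi\circ F=q\si^{-1}\chi$ for $\chi\in X(T)$. It permutes $\Delta$.

Throughout, $\mu$ is a dominant cocharacter of $T$ with
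$\langle\be,\mu\rangle\leq 1$ for all $\be\in\Phi$. Let $I\subseteq\Delta$ be the
set of simple roots of its centralizer $L$, and let $w_I$ be the longest element
of the Weyl group of $L$. Put $P=LU$ and $Q=F(LU^+)$, with unipotent radicals
$U_P$ and $U_Q$. A bar denotes the projection of a parabolic subgroup onto its
Levi factor containing $T$. Put $B_L=B\cap L$ and $U_L^+=U^+\cap L$.

The induced module $H^0(\nu)$ consists of all $\phi\in k[G]$ with
$\phi(gb)=\nu(b)^{-1}\phi(g)$ for $b\in B$. The module $H^0_L(\la)\subset k[L]$
is defined likewise, and $\ep:H^0_L(\la)\to k$ is evaluation at $1$. The Weyl
module of $L$ with highest weight $\la$ is $V_L(\la)$. If $N$ is a subgroup of
$U$ or $U^+$ normalized by $T$, we grade its coordinate ring by
\[
k[N]_\be=\{\phi\ :\ \phi(tnt^{-1})=\be(t)\phi(n)\text{ for all }t\in T\}.
\]

\subsection{The Zip Group}
The connected group
\[
E=\{(x,y)\in P\times Q\ :\ F(\bar x)=\bar y\}
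\]
acts on $G$ by $(x,y)\cdot g=xgy^{-1}$, and $\Zip=[E\backslash G]$. We will use
the subgroups
\[
E_B=\{(x,y)\in E: x\in B\},\qquad E^\sharp=\{(x,y)\in E: x\in L\}.
\]
The following fact is standard (cf.\ \cite{PWZ,KW}).

\begin{obs}[A]
One has $\dim E=\dim G$, and the orbit $E\cdot 1$ is dense in $G$.
\end{obs}

Let $\dot z$ represent $w_{\si(I)}w_0$ and put $F'(g)=\dot z^{-1}F(g)\dot z$. Then
\[
\chi\circ F'=q\psi^{-1}\chi\quad\text{and}\quad F'(U_\be)=U_{\psi\be},
\qquad\text{where }\psi=\si w_0w_I .
\]
Note that $I':=\psi(I)\subseteq\Delta$. The group $P'=\dot z^{-1}Q\dot z$ contains
$B$ and has Levi factor $L'=F'(L)$. The map $g\mapsto g\dot z$ transforms the
action of $E$ into
\[
(x,y)\star g=x\,g\,(\dot z^{-1}y\dot z)^{-1}.
\]
Thus $l\in L$, viewed as $(l,F(l))\in E$, acts by $l\star g=lgF'(l)^{-1}$. We use
the action $\star$ until the end of Section 4.

\begin{obs}[B]
Under $\star$ the group $E_B$ acts through $B\times B$, and it is transitive on
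$B$.
\end{obs}

Indeed, $F'(B_L)U_{P'}=B$. For each $b\in B$ the map $B\to B$,
$x\mapsto xbF'(\bar x)^{-1}$, has bijective differential. Hence all orbits in the
connected group $B$ are open.

\subsection{Zip Schemes and Their Cones}
A morphism $\zeta:X\to\Zip$ is an $E$-torsor $\tX\to X$ together with an
equivariant map $\pi:\tX\to G$. The flag space of $X$ is $E_B\backslash\tX$. For
$\al\in\Delta$ let $P_\al=B\cup Bs_\al B$, and set
\[
\tX_0=\pi^{-1}(B),\qquad \tX_\al=\pi^{-1}(P_\al).
\]
The quotients $E_B\backslash\tX_\al$ are the closed flag strata of length one. We
call a non-empty $k$-scheme $X$ of finite type over $\Zip$ a \emph{zip scheme} if
it satisfies the hypotheses of the conjecture in \cite{GK1}, namely:
\begin{itemize}
\item[(Z1)] $\zeta$ is smooth, and it is surjective on every connected component
of $X$;
\item[(Z2)] for all $\al\in\Delta$, every $E_B$-invariant regular function on
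$\tX_\al$ is locally constant.
\end{itemize}
If $X$ is proper, then (Z2) follows from (Z1).

A \emph{form of weight} $\la\in X(T)$ on $X$ is a morphism
$\mathbf f:\tX\to H^0_L(\la)$ such that $\mathbf f(e\,a)=\bar x\,\mathbf f(a)$
for $e=(x,y)\in E$ and $a\in\tX$. By Frobenius reciprocity it is equivalent to
give the function $f=\ep\circ\mathbf f$, which is subject to
\begin{equation}\label{semi}
f(e\,a)=\la(x)f(a)\qquad\text{for } e=(x,y)\in E_B .
\end{equation}
Any function on an $E_B$-variety satisfying (\ref{semi}) is said to have weight
$\la$. As in Section 1.1, $C_X$ is the set of $\la$ such that there is a non-zero
form of weight $N\la$ for some $N>0$. Replacing $\tX$ by $G$ defines $\Cz$.
Replacing in addition $E$ by $E^\sharp$ defines a cone $\Cs$. Clearly
$\Cz\subseteq\Cs$, and $\Cz\subseteq C_X$ for every zip scheme.

\subsection{Good Filtrations}
Let $G\times G$ act on $A=k[G]$ by $((x,y)\phi)(g)=\phi(x^{-1}gy)$. For an
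integer $d\geq 0$, let $A_d$ be the largest $G\times 1$-submodule whose weights
$\chi$ all satisfy $2\hgt(\chi)\leq d$. This defines an exhaustive algebra
filtration by $G\times G$-submodules. The theorem of Donkin and Koppinen
\cite[II 4.20, A.15]{Jan} gives
\[
\gr A=\bigoplus_{\nu\in X(T)_+}H^0(\nu)\otimes H^0(\nu^*).
\]
The summand indexed by $\nu$ lies in degree $2\hgt(\nu)$. It is the image of a
submodule $M_{\leq\nu}\subseteq A_{2\hgt(\nu)}$ which is filtered by the modules
$H^0(\nu')\otimes H^0(\nu'^*)$ with $\nu'\leq\nu$.

For an $L'$-module $M$, let $M^{[F']}$ be its pullback to $L$. The next result is
the parabolic analogue of \cite[Proposition 2.4]{BNP}. Part (a) is well known
(cf.\ \cite{Gr}).

\begin{prop}
Let $K=1$ or $K=U_P$, and let $L$ act on $A^{K\times U_{P'}}$ through
$l\mapsto(l,F'(l))$.
\begin{itemize}
\item[(a)] The algebra $\gr A$ is reduced.
\item[(b)] For the induced filtration, $\gr(A^{K\times U_{P'}})$ is the subalgebra
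\[
\bigoplus_{\nu\in X(T)_+}H^0(\nu)^K\otimes\big(V_{L'}(\nu)^*\big)^{[F']}
\]
of $\gr A$.
\end{itemize}
\end{prop}

\begin{proof}
(a) The nilradical is a graded $G\times G$-submodule. If it is non-zero, it
contains a non-zero vector of weight $(\nu,\nu^*)$ in degree $d=2\hgt(\nu)$, for
some $\nu$. Lift this vector to a weight vector $\phi\in A_d$. Then $\phi^n$ is
non-zero of $T\times 1$-weight $n\nu$, so $\phi^n\notin A_{nd-1}$ for all $n$.
This is a contradiction.

(b) The $U_{P'}$-invariants of $H^0(\nu^*)$ are the sum of the weight spaces with
weights in $-\nu+\mathbb ZI'$. They form the $L'$-module $V_{L'}(\nu)^*$
(cf.\ \cite{D}, \cite[II 5.21]{Jan}). In the same way $H^0(\nu)^{U_P}$ is the sum
of the weight spaces with weights in $w_0\nu+\mathbb ZI$. So the displayed module
is $(\gr A)^{K\times U_{P'}}$, and it remains to lift its weight vectors to
invariants. The weights of $M_{\leq\nu}$ are $\geq w_0\nu$ for $T\times 1$, and
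$\geq-\nu$ for $1\times T$. Hence any lift to a weight vector of $M_{\leq\nu}$ is
fixed by $K\times U_{P'}$.
\end{proof}

\subsection{}
We can now describe two of the cones in the notation of (\ref{crit}).

\begin{thm}
One has $\Cz=C(U_P)$ and $\Cs=C(1)$.
\end{thm}

\begin{proof}
Take $K=U_P$ for $\Cz$ and $K=1$ for $\Cs$. The forms of weight $N\la$ are the
$L$-invariants in $A^{K\times U_{P'}}\otimes H^0_L(N\la)$. By Proposition 2.4(b),
the symbol of a non-zero form gives, for some $\nu$, a non-zero element of
\begin{equation}\label{hom}
\Hom_L\big(V_{L'}(\nu)^{[F']},\,H^0(\nu)^K\otimes H^0_L(N\la)\big).
\end{equation}
The module $V_{L'}(\nu)^{[F']}$ is generated by a highest weight vector, so it is
a quotient of $V_L(\nu\circ F')$. Thus (\ref{crit}) holds.

Conversely, let $\theta$ be a non-zero homomorphism as in (\ref{crit}). Its values
are functions on $G\times L$. The semilinear map $v\mapsto\theta(v)^q$ is a
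non-zero homomorphism from the $q$th Frobenius twist of $V_L(\nu\circ F')$ to
$H^0(q\nu)^K\otimes H^0_L(qN\la)$. Since $F':L\to L'$ is the relative Frobenius
map followed by an isomorphism, this twist is $V_{L'}(q\nu)^{[F']}$. After
multiplying $\nu$ and $N$ by $q$, we may therefore assume that (\ref{hom}) is
non-zero.

Put $S=\bigoplus_{n\geq 0}H^0_L(n\la)$. Consider the surjection of bigraded
$L$-algebras
\[
\Big(\bigoplus_{d\geq 0}A_d^{K\times U_{P'}}\Big)\otimes S\longrightarrow
\gr(A^{K\times U_{P'}})\otimes S .
\]
The target has a non-zero homogeneous invariant with $n=N$. By Proposition 2.4(a)
it is not nilpotent. Since $L$ is geometrically reductive, some power of it lifts
to an invariant \cite[Lemma A.1.2]{MFK}, which we may take to be homogeneous. The
lift is a non-zero form whose weight is a positive multiple of $\la$.
\end{proof}

\begin{rem}
The ring of all forms on $\Zip$ is $(A^{U_P\times U_{P'}}\otimes k[L]^{U\cap L})^L$.
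Both tensor factors are finitely generated \cite{D}, and hence so is this ring.
Finite generation was conjectured in \cite{K1}; see also \cite{K2}.
\end{rem}

\section{Leading Terms}

In this section we prove that $C_X\subseteq\Cs$. The grading by height is used
much as in the work of Lin and Nakano \cite{LN}: it pushes the contribution of
Frobenius into higher order terms.

\subsection{Root Combinatorics}
Define $h(\nu)=\nu\circ F'-\nu=(q\psi^{-1}-1)\nu$. This is an automorphism of
$X(T)\otimes\mathbb Q$. For $\al\in\Delta$ put
\[
\xi_\al=(q\psi-1)^{-1}\al^\vee=\sum_{j\geq 1}q^{-j}\psi^{-j}\al^\vee,
\qquad d_\al=1+\langle\al,\xi_\al\rangle .
\]
Then
\begin{equation}\label{dual}
\langle h(\nu),\xi_\al\rangle=\langle\nu,\al^\vee\rangle .
\end{equation}
The following lemma is the only source of the restriction $q\geq 3$.

\begin{lem}
Let $\al\in\Delta$.
\begin{itemize}
\item[(a)] One has $d_\al>0$.
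\item[(b)] If $q\geq 3$, then $\langle\be,\xi_\al\rangle\leq d_\al$ for all
$\be\in\Delta$. In other words, $d_\al\rho^\vee-\xi_\al$ is dominant.
\end{itemize}
\end{lem}

\begin{proof}
Let $\widetilde\Delta$ consist of $\Delta$ and the lowest roots of the irreducible
components of $\Phi$. As $\mu$ is minuscule, $w_0w_I$ permutes $\widetilde\Delta$
\cite[VI \S 2.3]{Bou}, and hence so does $\psi$. Distinct elements of
$\widetilde\Delta$ have non-positive inner product. Thus
$\langle\be,\xi_\al\rangle\leq 0$ if $\be\in\Delta$ is not in the $\psi$-orbit of
$\al$. For $\be=\al$ the inequality in (b) is trivial.

Let $m$ be the length of the orbit, and put $c_j=\langle\psi^j\al,\al^\vee\rangle$
for $j\in\mathbb Z/m$. Then $c_0=2$, and $c_j=c_{-j}\leq 0$ for $j\neq 0$. The sum
of the roots in the orbit has non-negative square length, so
$\sum_{j\neq 0}c_j\geq-2$. Set
\begin{align*}
D&=(1-q^{-m})d_\al=1+q^{-m}+\sum_{0<j<m}c_jq^{-j},\\
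D_i&=(1-q^{-m})\langle\psi^{-i}\al,\xi_\al\rangle
=\sum_{j=1}^mc_{j-i}q^{-j}\leq 2q^{-i}\qquad(0<i<m).
\end{align*}
We must show that $D>0$, and that $D_i\leq D$ when $q\geq 3$.

If $\sum_{j\neq 0}c_j=0$, then $D\geq 1$. If the sum is $-1$, then $m$ is even and
$D=1-y+y^2\geq 3/4$, where $y=q^{-m/2}$. In both cases we are done, since
$D_i\leq 2/3$ for $q\geq 3$.

If the sum is $-2$, then $D=(1-y)(1-y')>0$, where $y=q^{-e}$ and $y'=q^{e-m}$ for
some $0<e<m$. Let $q\geq 3$. Then $D_i\leq 2/9<4/9\leq D$ for $i\geq 2$. Finally
$D_1=q^{-1}(2-y-y')$, so that
\[
\frac{D_1}{D}=\frac1q\Big(\frac1{1-y}+\frac1{1-y'}\Big)\leq\frac3q\leq 1.\qedhere
\]
\end{proof}

\subsection{Stable Ideals}
For $\al\in\Delta$ let $N_\al$ be the unipotent radical of the parabolic subgroup
opposite to $P_\al$. Then $U^+=N_\al U_\al$ and $k[U^+]=k[N_\al][x_\al]$, where
$x_\al$ is a coordinate on $U_\al$.

Let $(N,R)$ be either $(U^+,B)$ or $(N_\al,P_\al)$. The set $NR\cong N\times R$ is
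an open neighborhood of $R$ in $G$, and we view elements of $k[N]$ as functions on
it. Let $\cI_{\nless\be}$ (resp.\ $\cI_{\nleq\be}$) be the ideal generated by all
$k[N]_{\be'}$ with $\be'\nless\be$ (resp.\ $\be'\nleq\be$). Then
$\cO/\cI_{\nless\be}$ is a finite iterated extension of copies of $\cO_R$, and
\[
\cI_{\nless\be}/\cI_{\nleq\be}=k[N]_\be\otimes\cO_R .
\]

\begin{lem}
Let $\phi\in k[N]_\be$ and $b_1,b_2\in B$. Near $R$, the function
$g\mapsto\phi(b_1gb_2)-\be(b_1)\phi(g)$ lies in the ideal generated by the
$k[N]_{\be'}$ with $\be'>\be$. Hence $\cI_{\nless\be}$ and $\cI_{\nleq\be}$ are
$E_B$-stable, and the class of $\phi$ in their quotient has weight $\be$.
\end{lem}

\begin{proof}
The function $\phi$ is right $B$-invariant, and the claim is clear for $b_1\in T$.
The function $(u,n)\mapsto\phi(un)$ is regular near $U\times\{1\}$ in $U\times N$.
Its Taylor series along $U\times\{1\}$ is homogeneous of degree $\be$ under
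conjugation by $T$. Now $k[U]_\delta=0$ unless $\delta\leq 0$, and $k[U]_0=k$. So
the series is $\phi(n)$ plus terms in $k[U]_{\be-\be'}\otimes k[N]_{\be'}$ with
$\be'>\be$.
\end{proof}

\subsection{Strata of Length One}
For the rest of Section 3, let $X$ be a connected zip scheme and let $f$ be a
non-zero function of weight $\la$ on $\tX$. By (Z1), $\tX$ is smooth and
irreducible, and $\tX_0$ and $\tX_\al$ are smooth and non-empty.

The composite $\pi^{-1}(U^+B)\to U^+B\to U^+$ is smooth, with fiber $\tX_0$ over
$1$. Cover $\tX_0$ by affine open sets $Z$. The completion of $\tX$ along $Z$ is
isomorphic over $\widehat U^+$ to $\widehat U^+\times Z$, where $\widehat U^+$ is
the completion of $U^+$ at $1$. Fix such isomorphisms. Then $f$ has Taylor
expansions, which are power series on $\widehat U^+$ with coefficients in $k[Z]$.
They are non-zero because $\tX$ is irreducible.

Let $\Gamma$ be the set of $\ga$ such that one of these expansions has a non-zero
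component in $k[U^+]_\ga\otimes k[Z]$. Let $\Gamma_\al$ be the set of pairs
$(\be,j)$ such that one of them has a non-zero component in
$k[N_\al]_\be\,x_\al^j\otimes k[Z]$. Thus
$\Gamma=\{\be+j\al:(\be,j)\in\Gamma_\al\}$. Define
\[
c_\al(\be,j)=\langle\be,\xi_\al\rangle+jd_\al=\langle\be+j\al,\xi_\al\rangle+j .
\]

\begin{prop}
Let $\be$ be minimal for $\leq$ among the first entries of elements of
$\Gamma_\al$. Let $j$ be minimal with $(\be,j)\in\Gamma_\al$. Then
$c_\al(\be,j)\leq\langle\la,\xi_\al\rangle$.
\end{prop}

\begin{proof}
Let $\tX_\al^\circ$ be the union of those components of $\tX_\al$ that meet
$\tX_0$. It is $E_B$-stable. We pull back the ideals of Section 3.2 for
$(N_\al,P_\al)$ along the flat map $\pi$. By the choice of $\be$, the image of $f$
in $\cO_{\tX}/\cI_{\nless\be}$ vanishes near $\tX_0$. This sheaf is an iterated
extension of copies of $\cO_{\tX_\al}$, so the image vanishes along all of
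$\tX_\al^\circ$.

Write the class of $f$ in $\cI_{\nless\be}/\cI_{\nleq\be}$ in terms of a basis of
$k[N_\al]_\be$, and let $f'$ be a non-zero coefficient. It is a regular function
on $\tX_\al^\circ$, of weight $\la-\be$ by Lemma 3.2. By the choice of $j$ it
vanishes to order at least $j$ along the divisor $\tX_0$.

For $\eta\in X(T)$ define a unit on $Bs_\al B$ by
\[
H_\eta(b_1\dot s_\al b_2)=(s_\al\eta)(b_1)^{-1}\eta(b_2)^{-1}.
\]
As a rational function on $P_\al$ it has divisor
$\langle\eta,\al^\vee\rangle\,[B]$. (For $SL_2$ and the fundamental weight it is
the upper right matrix entry, up to a scalar.) Its weight is
\[
\eta\circ F'-s_\al\eta=h(\eta)+\langle\eta,\al^\vee\rangle\al .
\]
Since $q\psi^{-1}-s_\al$ is invertible over $\mathbb Q$, we can choose $\eta$ and
$n>0$ such that this weight is $n(\la-\be)$. Pairing with $\xi_\al$ and using
(\ref{dual}) gives
\[
\langle\eta,\al^\vee\rangle\,d_\al=n\langle\la-\be,\xi_\al\rangle .
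\]
Suppose that $c_\al(\be,j)>\langle\la,\xi_\al\rangle$. Then
$\langle\eta,\al^\vee\rangle<nj$ by Lemma 3.1(a). Hence $(f')^n/\pi^*H_\eta$ is a
non-zero $E_B$-invariant regular function on $\tX_\al^\circ$ which vanishes on
$\tX_0$. Every component of $\tX_\al^\circ$ meets $\tX_0$, so this contradicts
(Z2).
\end{proof}

\subsection{Degree Bounds}
Proposition 3.3 concerns a different term of $f$ for each simple root. Lemma 3.1
allows us to transfer all of these inequalities to a single term.

\begin{prop}
Assume that $q\geq 3$. Let $\ga\in\Gamma$ have minimal height, and put
$\nu=h^{-1}(\la-\ga)\in X(T)\otimes\mathbb Q$. If $\al\in\Delta$ and
$(\be,j)\in\Gamma_\al$ satisfy $\be+j\al=\ga$, then
$j\leq\langle\nu,\al^\vee\rangle$.
\end{prop}

\begin{proof}
Choose a pair $(\be_1,j_1)$ as in Proposition 3.3 with $\be_1\leq\be$. The identity
\[
c_\al(\be,j)=d_\al\hgt(\be+j\al)-\langle\be,\,d_\al\rho^\vee-\xi_\al\rangle
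\]
holds for all pairs. We have $\hgt(\be+j\al)\leq\hgt(\be_1+j_1\al)$ by the choice
of $\ga$. Moreover $d_\al>0$, and $d_\al\rho^\vee-\xi_\al$ is dominant. Therefore
\[
\langle\ga,\xi_\al\rangle+j=c_\al(\be,j)\leq c_\al(\be_1,j_1)
\leq\langle\la,\xi_\al\rangle .
\]
The claim follows from (\ref{dual}).
\end{proof}

\subsection{The Action of the Levi Subgroup}
Let $\mathcal V_\la\subset k[U_L^+]$ be the space of functions $v\mapsto\ep(vw)$
with $w\in H^0_L(\la)$. Such a function determines $w$, because $U_L^+B_L$ is
dense in $L$. Let $\mathcal S_\la$ be the space of all $b\in k[U^+]$ such that
$v\mapsto b(vu)$ lies in $\mathcal V_\la$ for every $u\in U^+$. Both spaces are
stable under conjugation by $T$, and so they are graded. If $b\in\mathcal S_\la$,
then $b^N\in\mathcal S_{N\la}$.

\begin{lem}
Let $\ga\in\Gamma$ have minimal height. There is a point of $\tX_0$ at which the
$\ga$-component of the expansion of $f$ is a non-zero element of $\mathcal S_\la$.
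\end{lem}

\begin{proof}
Let $d=\hgt(\ga)$. Apply Lemma 3.2 to the pair $(U^+,B)$. Since $\ga$ is minimal in
$\Gamma$, the $\ga$-component of $f$ is a well defined map $\tX_0\to k[U^+]_\ga$,
of weight $\la-\ga$. By Observation 2.2(B) it is non-zero at some point $a$ with
$\pi(a)=1$. Let $b\in k[U^+]$ be the sum of all components of height $d$ at $a$.
It suffices to show that $b\in\mathcal S_\la$.

For $u\in U^+(k[[t]])$ write $u_t=\rho^\vee(t)u\rho^\vee(t)^{-1}$, where
$\rho^\vee$ acts through the adjoint group. If $a'\in\tX(k[[t]])$ is an arc
through $a$ with $\pi(a')=u_t$, then
\begin{equation}\label{arc}
f(a')\equiv t^d\,b(u(0))\pmod{t^{d+1}} .
\end{equation}
Fix $u\in U^+(k)$. Such an arc $a'$ exists because $\pi$ is smooth. For
$v\in U_L^+(k)$, let $v_t\in L(k[[t]])$ act on $a'$ through $E$. The new arc again
passes through $a$, and it lies over $v_tu_tF'(v_t)^{-1}$. Since
$\psi(I)\subseteq\Delta$, the map $\psi$ preserves the heights of the roots of
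$L$. Hence $F'(v_t)=F'(v)_{t^q}$, and
\[
v_tu_tF'(v_t)^{-1}=(vuv')_t,\qquad\text{where } v'=(F'(v)^{-1})_{t^{q-1}}
\equiv 1\pmod t .
\]
By (\ref{arc}), $b(vu)$ is the coefficient of $t^d$ in
$f(v_ta')=\ep(v_t\mathbf f(a'))$. As $\mathcal V_\la$ is graded, every coefficient
of this series, viewed as a function of $v$, lies in $\mathcal V_\la$.
\end{proof}

\subsection{An Upper Bound}
The two preceding results say that the leading term is a highest weight vector in
a tensor product. This way of recognizing highest weight vectors goes back to
Parthasarathy, Ranga Rao and Varadarajan \cite{PRV}.

\begin{thm}
Assume that $q\geq 3$. Then $C_X\subseteq\Cs$ for every zip scheme $X$.
\end{thm}

\begin{proof}
We may assume that $X$ is connected and carries a non-zero form of weight $\la$.
Let $\ga$ and $\nu$ be as in Proposition 3.4, and let $b_0\in k[U^+]_\ga$ be the
element given by Lemma 3.5. For every $\al\in\Delta$, the degree of $b_0$ in
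$x_\al$ is at most $\langle\nu,\al^\vee\rangle$. In particular $\nu$ is dominant.
Choose $N>0$ such that $\nu'=N\nu$ lies in $X(T)$, and define a function on $U^+B$
by
\[
b(uy)=\nu'(y)^{-1}b_0(u)^N\qquad(u\in U^+,\ y\in B).
\]
The function $uy\mapsto\nu'(y)^{-1}x_\al(u)^j$ on $U_\al B$ extends to $P_\al$ when
$0\leq j\leq\langle\nu',\al^\vee\rangle$. Hence $b$ extends to each open set
$N_\al P_\al$. The complement of $U^+B\cup\bigcup_\al N_\al P_\al$ has codimension
at least two in $G$, so $b\in H^0(\nu')$. Since $h(\nu')+N\ga=N\la$, we have
\begin{equation}\label{wt}
b(tgF'(t)^{-1})=\la(t)^Nb(g)\qquad(t\in T).
\end{equation}

The function $v\mapsto b(vg)$ lies in $\mathcal V_{N\la}$ for $g\in U^+B$, and
hence for all $g\in G$. So the formula $\ep(v\,\mathbf b(g))=b(vg)$ defines a
non-zero morphism $\mathbf b:G\to H^0_L(N\la)$. We view it as an element of
$H^0(\nu')\otimes H^0_L(N\la)$. By construction $\mathbf b(vg)=v\,\mathbf b(g)$ for
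$v\in U_L^+$, so $\mathbf b$ is fixed by $U_L^+$. From (\ref{wt}) we get
$\mathbf b(tgF'(t)^{-1})=t\,\mathbf b(g)$, and therefore
\[
t\,\mathbf b(t^{-1}g)=\mathbf b(gF'(t)^{-1})=\nu'(F'(t))\,\mathbf b(g).
\]
Thus $\mathbf b$ has weight $\nu'\circ F'$. The universal property of Weyl modules
gives (\ref{crit}) with $K=1$, and Theorem 2.5 shows that $\la\in\Cs$.
\end{proof}

\section{A Sharp Bound}

\subsection{}
We first verify the analogue of (Z2) for the stack $[E^\sharp\backslash G]$. Put
$E_B^\sharp=E^\sharp\cap E_B$. This group is generated by $B_L$, acting by $\star$,
and by $U_{P'}$, acting by right translation.

\begin{lem}
For every $\al\in\Delta$, the $E_B^\sharp$-invariant regular functions on $P_\al$
are constant.
\end{lem}

\begin{proof}
Let $\phi\neq 0$ be invariant, and let $W$ be the span of its left translates under
$B_L$. Since $B=F'(B_L)U_{P'}$, this is also the span of its right translates under
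$B$. Decompose $\phi=\sum\phi_\chi$ into weight vectors for right translation by
$T$. Each $\phi_\chi$ lies in $W$ and is fixed by the $\star$-action of $T$. Left
translations preserve right weights, so the weights of the $B$-module $W$ are the
$\chi$ with $\phi_\chi\neq 0$.

Let $-\nu$ be a minimal weight of $W$. Then $\phi_{-\nu}$ is right $U$-invariant,
so it lies in $\ind_B^{P_\al}\nu$. This space has a basis of functions whose
weights for the $\star$-action of $T$ are $h(\nu)+j\al$, where
$0\leq j\leq\langle\nu,\al^\vee\rangle$. Hence $h(\nu)+j\al=0$ for one such $j$.
Pairing with $\xi_\al$ yields
\[
(\langle\nu,\al^\vee\rangle-j)+jd_\al=0 .
\]
By Lemma 3.1(a) we get $j=0$, and so $\nu=0$. Thus $\phi_0$ is a non-zero constant.
The invariant function $\phi-\phi_0$ has no component of weight zero, so by what
we have just shown it vanishes.
\end{proof}

\subsection{}
It remains to replace the stack by a scheme.

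\begin{thm}
There is a smooth connected zip scheme $X^\sharp$ with $C_{X^\sharp}=\Cs$.
\end{thm}

\begin{proof}
Embed $L$ as a closed subgroup of $PGL_n$ for some $n\geq 2$. Let $\mathbb P^\circ$
be the variety of $n\times(n+1)$ matrices of rank $n$, taken up to scalars. Its
complement in projective space has codimension two, so $\cO(\mathbb P^\circ)=k$.
It is a Zariski locally trivial $PGL_n$-torsor over $\mathbb P^n$, and hence an
$L$-torsor over a variety $L\backslash\mathbb P^\circ$. Let $E^\sharp$ act on
$\mathbb P^\circ$ through $L$, and put
\[
X^\sharp=E^\sharp\backslash(G\times\mathbb P^\circ)
=L\backslash(G/U_{P'}\times\mathbb P^\circ).
\]
The variety $G/U_{P'}$ is quasi-affine, so by descent $X^\sharp$ is a scheme,
quasi-affine over $L\backslash\mathbb P^\circ$. It is smooth and connected. The
maps $X^\sharp\to[E^\sharp\backslash G]\to[E\backslash G]$ are smooth and
surjective, which gives (Z1).

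Since $E_B\backslash E=E_B^\sharp\backslash E^\sharp$, the flag space of $X^\sharp$
is $E_B^\sharp\backslash(G\times\mathbb P^\circ)$. Its closed strata of length one
are $E_B^\sharp\backslash(P_\al\times\mathbb P^\circ)$. All regular functions are
constant along $\mathbb P^\circ$. Hence (Z2) follows from Lemma 4.1, and the forms
on $X^\sharp$ are exactly those which define $\Cs$.
\end{proof}

\begin{cor}
Assume that $q\geq 3$. The equality $C_X=\Cz$ holds for all zip schemes if and only
if $\Cs=\Cz$.
\end{cor}

\section{Uniform Cocharacters}

Let $I_0=\bigcap_i\si^i(I)$. We call $\mu$ \emph{uniform} if $\Delta\setminus I_0$
has at most one element in each irreducible component of $\Phi$. This is the
hypothesis of Section 1.2(ii). It holds if $\si(I)=I$. It also holds if each
component has at most one minuscule coweight, as in types $A_1$, $B_n$, $C_n$ and
$E_7$. From now on we use the original action $(x,y)\cdot g=xgy^{-1}$.

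\subsection{Integrality}
Assume that $\mu$ is uniform. Let $P_0=L_0U_0\supseteq B$ be the parabolic subgroup
of type $I_0$, with opposite $L_0U_0^+$. These groups are $F$-stable, and
$U_P\subseteq U_0$, $U_Q\subseteq U_0^+$. Let $\mu_0$ be the sum of the fundamental
coweights belonging to $\Delta\setminus I_0$. By uniformity, the decomposition
\[
\mathfrak g=\mathfrak u_0\oplus\Lie L_0\oplus\mathfrak u_0^+
\]
is the decomposition into the weight spaces of $\mu_0$ for the weights $-1$, $0$,
$1$. In particular $U_0$ is a vector group on which $\mu_0$ acts by scalars. Hence
$L_0$ acts linearly on $U_0$, and $U_0\cong\mathfrak u_0$ equivariantly.

\begin{lem}
Let $\cO\supset k$ be a valuation ring with fraction field $\mathbb K$. Let
$l\in L_0(\mathbb K)$ and $m=lF(l)^{-1}$. Suppose that $g=umu'$ lies in $G(\cO)$ for
some $u\in U_0(\mathbb K)$ and $u'\in U_Q(\mathbb K)$. Then
\begin{itemize}
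\item[(a)] $l\,U_0(k)\,l^{-1}\subseteq U_0(\cO)$;
\item[(b)] $\phi(g_0m)\in\cO$ for all $g_0\in G(\cO)$ and all right
$U_Q$-invariant $\phi\in k[G]$.
\end{itemize}
\end{lem}

\begin{proof}
(a) The group $U_0$ acts trivially on $\mathfrak u_0$, and $U_0^+$ acts trivially on
$\mathfrak g/\Lie(L_0U_0^+)\cong\mathfrak u_0$. So the
$(\mathfrak u_0,\mathfrak u_0)$-block of $\Ad(g^{-1})$ is
$\Ad(m^{-1})|_{\mathfrak u_0}$, which therefore has entries in $\cO$. Let $R$ be the
matrix of $\Ad(l)|_{\mathfrak u_0}$ in an $\Fq$-rational basis. The matrix of
$F(l)=m^{-1}l$ is obtained from $R$ by raising all entries to the $q$th power. If
$s$ is the least valuation of an entry of $R$, it follows that $qs\geq s$. Hence
$s\geq 0$.

(b) The right $U_Q$-invariant functions form a rational $G$-module under left
translation, so we may assume that $g_0=1$. Let $\phi_0$ be the component of $\phi$
of weight zero for conjugation by $\mu_0$. It is right $U_Q$-invariant, and it
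agrees with $\phi$ on $L_0$. Since $\mu_0^{-1}$ contracts $U_0$ and centralizes
$L_0$, we have $\phi_0(um)=\phi_0(m)$. Thus $\phi(m)=\phi_0(g)\in\cO$.
\end{proof}

\subsection{}
We now pass from $E^\sharp$ to $E$ by taking a norm along the open orbit. Norms
were used to construct forms on $\Zip$ in \cite{K1}.

\begin{thm}
Suppose that $\mu$ is uniform.
\begin{itemize}
\item[(a)] One has $\Cs=\Cz$.
\item[(b)] If $q\geq 3$, then $C_X=\Cz$ for every zip scheme $X$.
\end{itemize}
\end{thm}

\begin{proof}
Part (b) follows from (a) and Theorem 3.6. For (a), let
$\mathbf f:G\to H^0_L(\la)$ be a non-zero morphism with
\[
\mathbf f(l\,g\,u'F(l)^{-1})=l\,\mathbf f(g)\qquad(l\in L,\ u'\in U_Q).
\]
Let $W\subseteq H^0_L(\la)$ be the span of $\mathbf f(U_0(k))$. The set
$E^\sharp\cdot U_P=E\cdot 1$ is dense in $G$, so $W\neq 0$. Since $U_0$ is
$F$-stable, $W$ is stable under the unipotent group $U_0\cap L$. Choose a non-zero
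vector $w\in W$ fixed by this group. Then
\[
\phi(x,y)=\ep(\bar x\,w)
\]
is a non-zero function on $E$, of weight $\la$ for left translation by $E_B$. By
Observation 2.2(A), the orbit map $e\mapsto e\cdot 1$ makes $\mathbb K=k(E)$ an
extension of $k(G)$ of some finite degree $n$. The norm of $\phi$ is a non-zero
rational function on $G$ of weight $n\la$. It is regular provided that $\phi$ is
integral over $k[G]$. So it suffices to show that $\phi$ lies in every valuation
ring $\cO$ of $\mathbb K$ containing $k[G]$.

Let $(x,y)\in E(\mathbb K)$ be the generic point, so that $xy^{-1}\in G(\cO)$. We
claim that $\bar xw\in H^0_L(\la)\otimes\cO$. The variety $L/(P_0\cap L)$ is
projective, so $L(\mathbb K)=L(\cO)\,(P_0\cap L)(\mathbb K)$. Multiplying $(x,y)$
on the left by an element of $E(\cO)$ affects neither the hypothesis nor the claim.
We may thus assume that $\bar x=vl$, with $v\in(U_0\cap L)(\mathbb K)$ and
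$l\in L_0(\mathbb K)$. Then $\bar xw=lw$. With $m=lF(l)^{-1}$ we have
\[
xy^{-1}\in U_P(\mathbb K)\,v\,m\,F(v)^{-1}\,U_Q(\mathbb K)
\subseteq U_0(\mathbb K)\,m\,U_Q(\mathbb K),
\]
and so Lemma 5.1 applies. For $u\in U_0(k)$ it shows that the vector
\[
l\,\mathbf f(u)=\mathbf f(l\,u\,F(l)^{-1})=\mathbf f(lul^{-1}\cdot m)
\]
has coordinates in $\cO$. As $w$ is a linear combination of the vectors
$\mathbf f(u)$, the claim follows.
\end{proof}

\subsection{Shimura Varieties}
Let $(\mathbf G,\mathbf X)$ be a Shimura datum of Hodge type with reflex field
$\mathbf E$. Take a sufficiently small level which is hyperspecial at an odd prime
$p$, and a place $v\mid p$ of $\mathbf E$. Let $S$ be the geometric special fiber
of a smooth toroidal compactification of the integral canonical model. Let $G$ be
the reduction of $\mathbf G$ modulo $p$. Zhang's map \cite{Z} extends to a smooth
morphism $S\to\Zip$ \cite{An}, and this morphism is surjective on each connected
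component (see \cite{GK2} and the references given there). Being proper, $S$ is a
zip scheme.

If $\mathbf E_v=\mathbb Q_p$, then $\si(I)=I$. In Deligne's type $D^{\mathbb R}$ the
Galois conjugates of the special vertices meet each component of the Dynkin
diagram in a single vertex. Theorems 2.5 and 5.2 therefore give the following.

\begin{cor}
Suppose that $\mathbf E_v=\mathbb Q_p$, or that every simple factor of the adjoint
Shimura datum has type $A_1$, $B$, $C$ or $D^{\mathbb R}$. Then
$C_S=\Cz=C(U_P)$.
\end{cor}

This includes unitary Shimura varieties of any signature at totally split primes.
It also includes Hilbert--Siegel and orthogonal Shimura varieties at all odd
primes of good reduction.

\subsection{Split Groups}
For split groups the criterion (\ref{crit}) becomes a classical one. Let
$\mathsf V(\la)$ be the irreducible representation with highest weight $\la$ of the
complex group having the same root datum as $L$.

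\begin{cor}
Suppose that $G$ is split and $q\geq 3$, and let $X$ be a zip scheme.
\begin{itemize}
\item[(a)] An $L$-dominant weight $\la$ lies in $C_X$ if and only if
$\mathsf V(q\nu)$ occurs in $\mathsf V(\nu)\otimes\mathsf V(N\la)^*$ for some $N>0$
and some $\nu\in X(T)_+$.
\item[(b)] Let $G=GSp_{2g}$ and $L=GL_g\times\mathbb G_m$. Suppose that $\la$
restricts to the weight $(-k_g,\dots,-k_1)$ of $GL_g$, where
$k_1\geq\dots\geq k_g$. Then $\la\in C_X$ if and only if $k_1,\dots,k_g$ are the
eigenvalues of $qA'-A$ for some positive semidefinite Hermitian matrices $A,A'$
with the same eigenvalues.
\end{itemize}
\end{cor}

\begin{proof}
(a) Put $\kappa=w_Iw_0\nu$. Then $\nu\circ F'=q\kappa$ and
$H^0(\nu)^{U_P}=H^0_L(\kappa)$. The module $H^0_L(\kappa)\otimes H^0_L(N\la)$ has a
good filtration \cite[II 4.21]{Jan}. So for $K=U_P$ the dimension of the space in
(\ref{crit}) is the multiplicity of $\mathsf V(q\kappa)$ in
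$\mathsf V(\kappa)\otimes\mathsf V(N\la)$. Now dualize, use
$\mathsf V(\kappa)^*=\mathsf V(\nu^*)$, and replace $\nu^*$ by $\nu$.

(b) The factor $\mathbb G_m$ imposes no condition. Dominance of $\nu$ means that
$\nu_1\geq\dots\geq\nu_g\geq 0$. The triples of spectra of Hermitian matrices $A$,
$A''$, $A+A''$ form a rational polyhedral cone. Its rational points are the triples
of which some multiple has non-zero Littlewood--Richardson coefficient
(cf.\ \cite{Fu}). A non-empty rational polyhedron has a rational point, so it makes
no difference whether $\nu$ is taken to be real or rational. Thus (b) follows from
(a).
\end{proof}

In (b) the tuple $(k_1,\dots,k_g)$ is the classical weight of a Siegel modular form.
The choice $A=A'=1$ gives the weight $(q-1,\dots,q-1)$ of the Hasse invariant.

\section{Type $A_2\times A_2$}

In this section $q$ is arbitrary, $G=GL_3\times GL_3$, and
$F(g_1,g_2)=(g_2^{(q)},g_1^{(q)})$. The superscript indicates that all entries are
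raised to the $q$th power. The group $B$ is lower triangular, and $\mu$ has weights
$(1,1,0)$ and $(1,0,0)$. For $q=p$, the adjoint datum comes from a unitary Shimura
variety of signatures $(2,1)$ and $(1,2)$ over a real quadratic field, at an inert
prime which splits in the CM extension. So the conjecture of \cite{GK1} applies to
this datum.

\subsection{Some Semi-invariants}
Write the elements of $L$ as $(l_1,l_2)$, where
$l_1=\operatorname{diag}(A_1,a_1)$ and $l_2=\operatorname{diag}(a_2,A_2)$ with
$A_i\in GL_2$. They act by
\[
(g_1,g_2)\mapsto\big(l_1g_1(l_2^{(q)})^{-1},\ l_2g_2(l_1^{(q)})^{-1}\big).
\]
Consider the following submatrices, with their transformation rules under $L$.
\begin{align*}
s&=(g_1)_{\{1,2\},\{1\}}, & s&\mapsto a_2^{-q}A_1s,\\
r&=(g_2)_{\{1\},\{1,2\}}, & r&\mapsto a_2\,r\,(A_1^{(q)})^{-1},\\
c&=(g_1^{-1})_{\{2,3\},\{3\}}, & c&\mapsto a_1^{-1}A_2^{(q)}c,\\
y&=(g_2^{-1})_{\{3\},\{2,3\}}, & y&\mapsto a_1^q\,y\,A_2^{-1},\\
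C&=(g_1^{-1})_{\{2,3\},\{1,2\}}, & C&\mapsto A_2^{(q)}CA_1^{-1}.
\end{align*}
All five are invariant under $U_Q$, and the first four are also invariant under
$U_P$. Hence the functions
\[
h_1=y^{(q)}c,\qquad h_2=r\,s^{(q)},\qquad\delta=\det g_1\,(\det g_2)^q
\]
are semi-invariant under $E$. Their characters are $a_1^{q^2-1}$, $a_2^{1-q^2}$ and
$(\det l_1)^{1-q^2}$. The $2\times 2$ determinant
\[
\vartheta=\det\begin{pmatrix}r\\ (y^{(q)}C)^{(q)}\end{pmatrix}
\]
is semi-invariant under $E^\sharp$, with character
\[
\la=a_2\,a_1^{q^3+q}(\det l_1)^{-q}.
\]

\subsection{}
The weight $\la$ separates the two cones.

\begin{thm}
For the above datum, $\la\in\Cs$ and $\la\notin\Cz$. In particular, the zip scheme
$X^\sharp$ of Theorem 4.2 satisfies $C_{X^\sharp}\neq\Cz$.
\end{thm}

\begin{proof}
If $g_2=1$ and $g_1$ is the permutation matrix of $(2\,3)$, then $\vartheta=1$. So
$\vartheta\neq 0$ and $\la\in\Cs$.

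Suppose that $f$ is a non-zero form of weight $N\la$ on $\Zip$, with $N>0$. Since
$\la$ is a character of $L$, the function $f$ is semi-invariant under $E$. The
functions
\[
f^{q^2-1}h_2^N\qquad\text{and}\qquad(h_1^{q^3+q}\delta^q)^N
\]
are non-zero and have the same character. As $E$ has a dense orbit, they are
proportional. Now let $g_2=1$ and let $g_1$ be the permutation matrix of $(1\,2)$.
At this point $h_2=0$, while $h_1=1$ and $\delta\neq 0$. This is a contradiction.
\end{proof}

\begin{rem}
The scheme $X^\sharp$ satisfies (Z1) and (Z2), but it is not proper. Theorem 6.2
shows that these two hypotheses do not imply $C_X=\Cz$. It leaves open whether the
equality holds for projective zip schemes, or for Shimura varieties, when $\mu$ is
not uniform.
\end{rem}

\end{document}
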